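# The geometry of orbit closures of modules. Affine charts and universality of singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the singularities which occur in orbit closures of finite dimensional modules: up to smooth equivalence, they are exactly the reduced equidimensional ones. All of them occur at minimal degenerations, and over any fixed finitely controlled wild algebra, for instance for pairs of matrices under simultaneous conjugation. In particular, orbit closures need not be regular in codimension one. For a connected quiver, they all have this property precisely when the quiver is Dynkin or Euclidean. The proof rests on the computation of one principal affine chart in a Grassmannian of submodules.

## 1. Introduction, conventions, and background

Let $\Lambda$ be a finitely generated algebra over an algebraically closed field $K$ of arbitrary characteristic. The left $\Lambda$-module structures on $K^d$ form an affine variety $\operatorname{Mod}^d_\Lambda$, whose $\operatorname{GL}_d$-orbits $\mathcal O(M)$ are the isomorphism classes. One says that $M$ *degenerates* to $N$, and writes $M\le N$, if $N\in\overline{\mathcal O(M)}$. The *codimension* of the degeneration is $\dim\mathcal O(M)-\dim\mathcal O(N)$, and a proper degeneration is *minimal* if no third orbit lies in between. Our subject is the problem of deciding which singularities $\overline{\mathcal O(M)}$ can have at $N$; see [**24**] for a survey.

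Bongartz [**4**] classified the singularities at minimal degenerations for Dynkin quivers, and Bender and Bongartz [**1**] did so for the Kronecker quiver. All of these are normal and Cohen–Macaulay. Answering a question from [**4**], Zwara [**22**] proved that, over any algebra, an orbit closure is smooth along each orbit of codimension one. This gives regularity in codimension one when the closure consists of finitely many orbits, but leaves open the case of a boundary divisor swept out by infinitely many. Bobiński [**3**] established regularity in codimension one for directing modules. In the opposite direction, Zwara [**21**] found an orbit closure of Kronecker modules which is neither unibranch nor Cohen–Macaulay, and Chindris [**8**] carried this example over to all representation-infinite acyclic quivers.

We give a complete answer (Theorem E): *up to smooth equivalence, a singularity occurs in an orbit closure if and only if it is reduced and equidimensional, and then it occurs at a minimal degeneration.* The algebra may be prescribed. Any finitely controlled wild algebra will do, in particular the path algebra of any wild quiver. The resulting orbit closures include, to our knowledge, the first which are singular in codimension one.

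This is an instance of "Murphy's law" in the sense of Vakil [**18**]. Universality is known for varieties of uniserial modules [**13**] and for quiver Grassmannians [**16**], where one writes the equations of a given variety into the relations of an algebra or the structure maps of a module. That device does not suffice here. An orbit is smooth and rational, so the prescribed singularity has to be produced in the boundary.

The idea we use is due to Bongartz and Huisgen-Zimmermann [**5**]. They represent a uniserial module $P/C$ by the point $C$ of a Grassmannian of submodules of its projective cover. They then identify the principal affine chart of submodules complementary to a fixed subspace with an explicit affine variety. In Section 2, we carry out such an identification for the closure of a single $\operatorname{Aut}(P)$-orbit, allowing $P/C$ to be any module with simple top. We show that the chart can be made isomorphic to $Y\times\mathbb A^1$ for any irreducible affine variety $Y$ with a birational morphism to an affine space. We then show that these varieties $Y$ carry all reduced equidimensional singularities. Section 3 transfers the result to a fixed algebra and gives two applications.

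Throughout, modules are finite dimensional and functors are $K$-linear. Varieties are reduced but possibly reducible, and points are closed. Two pointed schemes of finite type over $K$ are *smoothly equivalent* if a third one maps to both by smooth morphisms respecting the base points. The equivalence classes are called *singularity types*, and $\operatorname{Sing}(M,N)$ denotes the type of $(\overline{\mathcal O(M)},N)$.

We will twice use the following standard way of comparing group actions. Given varieties $\mathcal X$ and $\mathcal X'$, each with an action of an algebraic group, call a pair of smooth morphisms
$$\mathcal X\xleftarrow{\ \alpha\ }W\xrightarrow{\ \beta\ }\mathcal X'$$
a *link* if $\alpha$ is surjective and two points of $W$ have their $\alpha$-images in one orbit exactly when they have their $\beta$-images in one orbit. A link defines an injection $O\mapsto O'$ on orbits by $\alpha^{-1}(O)=\beta^{-1}(O')$. Smooth morphisms are open, so $\alpha^{-1}(\overline O)=\beta^{-1}(\overline{O'})$, and this variety is smooth over both $\overline O$ and $\overline{O'}$. Hence the injection preserves and reflects inclusions of orbit closures, and it preserves their codimensions and singularity types. It also preserves minimality, because an orbit having some $O'$ in its closure meets the open set $\beta(W)$ and so comes from $\mathcal X$.

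## 2. Orbit closures inside Grassmannians. Realization of singularities

We begin by attaching a module with simple top to a matrix of linear forms.

**Definition.** Let $\Phi(z)=(\Phi_0(z)\mid\Phi_1(z))$ be a matrix of linear forms in $z=(z_0,\dots,z_n)$, with blocks of sizes $r\times r$ and $r\times m$. Let $E=K\oplus K^{n+1}$ be the local algebra whose radical $K^{n+1}$ has square zero. Make the space of rows $V=K^r\oplus K^r\oplus K^m$ into a right $E$-module by
$$(v_1,v_2,v_3)\cdot z=(0,\ v_1\Phi_0(z),\ v_1\Phi_1(z)),$$
and set
$$\Delta=\begin{pmatrix}E&0\\V&K\end{pmatrix},\qquad e=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad P=\Delta e=E\oplus V.$$
Every subspace of $V$ is a submodule of the radical of $P$. The group $\operatorname{Aut}_\Delta(P)=E^\times$ acts by right multiplication on the Grassmannian $\mathcal G$ of $r$-dimensional subspaces of $V$. We let $\mathcal Z\subseteq\mathcal G$ be the closure of the orbit of $C=K^r\oplus0\oplus0$. By $\mathcal Z^\circ$ we denote the affine open subset of $\mathcal Z$ consisting of those submodules which are complementary in $P$ to the subspace $E\oplus(K^r\oplus0\oplus K^m)$.

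Put $d=\dim P-r$. There is a link from $\mathcal G$ to $\operatorname{Mod}_\Delta^d$ which sends the orbit of $C'$ to $\mathcal O(P/C')$. It is a special case of a correspondence from [**6**] (see also [**14**]), and we recall the argument.

Let $W$ be the variety of linear surjections $\pi:P\to K^d$ with kernel in $\mathcal G$. Then $\alpha(\pi)=\ker\pi$ defines a principal $\operatorname{GL}_d$-bundle. Let $\beta(\pi)$ be the module structure on $K^d$ which makes $\pi$ a homomorphism. The modules $Z$ with $\dim eZ=\dim E$ form an open subset of $\operatorname{Mod}^d_\Delta$, over which the spaces $eZ$ form a vector bundle. For such $Z$, the kernel of any epimorphism $P\to Z$ is annihilated by $e$, and so lies in $V$. Hence $\pi\mapsto(\beta(\pi),\pi(e))$ identifies $W$ with the open set of generators in this bundle, and $\beta$ is smooth. The condition on orbits follows from uniqueness of projective covers.

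Next we describe the coordinate ring of $\mathcal Z^\circ$. Each point of $\mathcal Z^\circ$ is the row space of a unique matrix $(\,*\mid 1_r\mid *\,)$. Scalars act trivially on $\mathcal G$, so the orbit of $C$ consists of the row spaces $C(1+z)$ of the matrices $(1_r\mid\Phi_0(z)\mid\Phi_1(z))$. Put
$$t=1/z_0,\qquad x_i=z_i/z_0,\qquad R=K[x_1,\dots,x_n],\qquad \Psi=\Phi_0(1,x),$$
and assume $\det\Psi\neq0$. On the dense open set $\Omega\subseteq K^{n+1}$ where $z_0$ and $\det\Psi$ are nonzero, $C(1+z)$ is the row space of
$$\bigl(\ t\Psi^{-1}\ \big|\ 1_r\ \big|\ \Psi^{-1}\Phi_1(1,x)\ \bigr).\tag{1}$$
The image of $\Omega$ is dense in $\mathcal Z^\circ$. Consequently, $K[\mathcal Z^\circ]$ is the subalgebra of $K(t,x_1,\dots,x_n)$ generated by the entries of (1).

**Example.** Let $n=2$, write $x,y$ for $x_1,x_2$, and take
$$\Phi(z)=\left(\begin{array}{ccc|c}0&-z_1&-z_2&0\\z_1&z_0&0&0\\0&0&z_0&z_2\end{array}\right).$$
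With $s=t/x^2$ and $w=y^2/x^2$, the outer blocks of (1) are
$$s\begin{pmatrix}1&x&y\\-x&0&-xy\\0&0&x^2\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}w\\-wx\\y\end{pmatrix}.$$
So the open subset $w\ne0$ of $\mathcal Z^\circ$ has coordinate ring $K[x,y,s,w^{\pm1}]/(y^2-wx^2)$. This threefold is singular along the surface $x=y=0$. Thus the orbit closure of the $8$-dimensional module $P/C$ is singular in codimension one.

In the example, the chart adjoins one fraction to a polynomial ring. In fact, any finite set of fractions can be adjoined, and we can arrange at the same time that the boundary consists of fixed points.

**Theorem A.** *Let $B$ be a finitely generated algebra with $R\subseteq B\subseteq K(x_1,\dots,x_n)$, and let $Y=\operatorname{Spec}B$. Then $\Phi$ can be chosen so that $\mathcal Z^\circ\cong Y\times\mathbb A^1$, every point of $\mathcal Z^\circ$ outside the orbit of $C$ is fixed by $\operatorname{Aut}_\Delta(P)$, and $Y\times\{0\}$ consists of such points.*

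*Proof.* Write $B=K[p_1/q,\dots,p_m/q]$ with $p_j,q\in R$ and $q\neq0$. Put $g=q^2$ and $f_j=qp_j$, so that $f_j/g=p_j/q$. The additional factor $q$ will account for the fixed points.

Let $l$ bound the degrees of $g$ and the $f_j$. List the monomials of degree at most $l$ by increasing degree, and let $r$ be their number. For $f\in R$ of degree at most $l$, let $[f]\in K^r$ be its column of coefficients. For each monomial $\mu\ne1$ in the list, fix a factorization $\mu=x_i\mu'$. Let $\Phi_0(z)$ have first column $z_0[g]$, and let its column with index $\mu\neq1$ be $z_0[\mu]-z_i[\mu']$. Let $\Phi_1(z)$ have the columns $z_0[f_1],\dots,z_0[f_m]$. (This is the familiar way of expressing a polynomial as the determinant of a linear matrix.)

Let $U$ be obtained from $\Psi$ by replacing the first column by $[1]$. Then $U$ is unitriangular, hence invertible over $R$. The row $\omega$ of all monomials in our list satisfies $\omega U=(1,0,\dots,0)$ and $\omega[f]=f$. Therefore
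$$U^{-1}[f]=\binom{f}{b_f},\qquad U^{-1}\Psi=\begin{pmatrix}g&0\\b_g&1_{r-1}\end{pmatrix},$$
where the $b_f$ are columns over $R$. It follows that $\det\Psi=g$ and
$$\Psi^{-1}[f]=\binom{f/g}{b_f-(f/g)\,b_g}.\tag{2}$$

Put $s=t/g$. Applying (2) to the monomials, we see that all entries of $t\Psi^{-1}$ lie in $sR$, and that the upper left entry is $s$. Applying (2) to the $f_j$, we see that all entries of $\Psi^{-1}\Phi_1(1,x)$ lie in $B$, and that the top row is $(p_1/q,\dots,p_m/q)$. Hence $K[\mathcal Z^\circ]=B[s]$. Since $s$ is transcendental over $K(x_1,\dots,x_n)$, we obtain $\mathcal Z^\circ\cong Y\times\mathbb A^1$.

Inverting $t=q^2s$ in $B[s]$ yields $R[q^{-1},t^{\pm1}]=K[\Omega]$. So all points with $t\ne0$ belong to the orbit of $C$. This orbit has dimension $n+1>0$, and $t$ vanishes on $Y\times\{0\}$. It therefore remains to prove that every point $w\in\mathcal Z^\circ$ with $t(w)=0$ is fixed.

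Let $\mathfrak o$ be the local ring at $w$, and put $\varepsilon=qs$. Then $t=q\varepsilon$, and $\varepsilon(w)=0$ because $\varepsilon^2=ts$. An element $1+\gamma\in E^\times$ acts on the orbit by $z\mapsto z+\gamma$, and hence on the function field by
$$\gamma^*t=\frac{t}{1+\gamma_0t},\qquad\gamma^*x_i=\frac{x_i+\gamma_it}{1+\gamma_0t}.$$
Thus $\gamma^*f\in f+t\mathfrak o$ for all $f\in R$. Write $\gamma^*q=q+t\rho$ and $\gamma^*p_j=p_j+t\rho_j$ with $\rho,\rho_j\in\mathfrak o$. Then
$$\gamma^*(p_j/q)=\frac{p_j/q+\varepsilon\rho_j}{1+\varepsilon\rho},\qquad\gamma^*s=\frac{s}{(1+\gamma_0t)(1+\varepsilon\rho)^2}.$$
These functions lie in $\mathfrak o$ and have the same values at $w$ as $p_j/q$ and $s$. They define a morphism from a neighbourhood of $w$ to $\mathcal Z^\circ$ which fixes $w$. This morphism agrees with the action of $1+\gamma$ on a dense set, and hence on the whole neighbourhood. ∎

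Geometrically, $Y\times\mathbb A^1$ is a chart of a blow-up of $\mathbb P^{n+1}$ with centre in the hyperplane at infinity. Such blow-ups are well known as equivariant compactifications of vector groups [**7**].

The varieties $Y$ are irreducible and rational, but this puts no further restriction on their singularity types. The substitution $y\mapsto y+hu$ in the following proof is borrowed from the implicit function theorems of Tougeron and Elkik (see [**10**]).

**Proposition B.** *Let $X\subseteq\mathbb A^n$ be a closed subvariety of pure codimension $c$. Then there are a finitely generated algebra $B$ with $R\subseteq B\subseteq K(x_1,\dots,x_n)$ and a morphism $\theta:X\times\mathbb A^c\to\operatorname{Spec}B$ which is étale at every point of $X\times\{0\}$.*

*Proof.* Let $I$ be the ideal of $X$, and put $A=R/I$. On each irreducible component choose a smooth point of $X$. Then choose linear coordinates $x=(x_1,\dots,x_{n-c})$, $y=(y_1,\dots,y_c)$ such that projection to the $x$-coordinates is bijective on the tangent spaces at these points. Every component is then generically étale over $\mathbb A^{n-c}$. As $A$ is reduced, it is torsion-free over $K[x]$, and $A'=A\otimes_{K[x]}K(x)$ is a finite product of finite separable extensions of $K(x)$.

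Let $I'=I\cdot K(x)[y]$, so that $I'\cap R=I$. Since $A'$ is étale over $K(x)$, the conormal sequence gives an isomorphism
$$I'/I'^2\longrightarrow(A')^c,\qquad\psi\mapsto(\partial\psi/\partial y_1,\dots,\partial\psi/\partial y_c).$$
Let $\varphi'_1,\dots,\varphi'_c\in I'$ represent the preimages of the standard basis vectors. Then $\psi-\sum_j(\partial\psi/\partial y_j)\varphi_j'\in I'^2$ for every $\psi\in I$. We clear denominators in the $\varphi_j'$, and in these relations for a finite generating set of $I$. This yields a nonzero $h\in K[x]$ such that the elements $\varphi_j=h\varphi'_j$ lie in $I$ and satisfy
$$\partial\varphi_j/\partial y_i\equiv h\delta_{ij}\pmod I,\qquad hI\subseteq(\varphi_1,\dots,\varphi_c)+I^2.\tag{3}$$

Let $B\subseteq R[h^{-1}]$ be generated over $R$ by $h^{-1}I$ and the elements $v_j=\varphi_j/h^2$. It is finitely generated because $I$ is. Let $\mathfrak a$ be the ideal of $B$ generated by $h^{-1}I$ and the $v_j$.

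Consider the polynomial ring $A[u]=A[u_1,\dots,u_c]$ and its ideal $\mathfrak u=(u_1,\dots,u_c)$. Define
$$\theta^*:R[h^{-1}]\longrightarrow A[h^{-1}][u],\qquad x_i\mapsto\bar x_i,\quad y_j\mapsto\bar y_j+hu_j,$$
where bars denote classes modulo $I$. This makes sense because $h$ does not involve $y$. Since $h$ is not a zero divisor in $A$, the target contains $A[u]$. For $\psi\in I$, Taylor expansion gives
$$\theta^*\psi\ \in\ h\sum_j\overline{\partial\psi/\partial y_j}\;u_j+h^2\mathfrak u^2.$$
Hence $\theta^*(\psi/h)\in\mathfrak u$, and $\theta^*v_j\in u_j+\mathfrak u^2$ by (3). So $\theta^*$ maps $B$ into $A[u]$ and $\mathfrak a$ into $\mathfrak u$. This defines $\theta$.

The map $R\to B/\mathfrak a$ is onto and annihilates $I=h\cdot h^{-1}I$. The composite $A\to B/\mathfrak a\to A[u]/\mathfrak u=A$ is the identity, so $B/\mathfrak a=A$. Dividing the inclusion in (3) by $h^2$, we obtain
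$$h^{-1}I\subseteq\sum_jRv_j+(h^{-1}I)^2.$$
Thus the $v_j$ generate $\mathfrak a/\mathfrak a^2$. Sending indeterminates $T_j$ to the classes of the $v_j$, we get homomorphisms of graded $A$-algebras
$$A[T_1,\dots,T_c]\longrightarrow\operatorname{gr}_{\mathfrak a}B\longrightarrow\operatorname{gr}_{\mathfrak u}A[u]=A[u].$$
The first is onto, and the composite sends $T_j$ to $u_j$. So both are bijective, and $\theta^*$ induces isomorphisms $B/\mathfrak a^k\cong A[u]/\mathfrak u^k$ for all $k$. It follows that $\theta$ induces an isomorphism of completed local rings at each point of $X\times\{0\}$, which means that it is étale there. ∎

**Corollary C.** *Let $\xi$ be a point of an equidimensional closed subvariety $X\subseteq\mathbb A^n$. Then there are a finite dimensional algebra $\Delta$ and a minimal degeneration $M<N$ of $\Delta$-modules with simple top, of codimension $n+1$, such that $\operatorname{Sing}(M,N)$ is the type of $(X,\xi)$.*

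*Proof.* Take $B$ and $\theta$ from Proposition B, and apply Theorem A. Let $C'$ be the point $(\theta(\xi,0),0)$ of $Y\times\mathbb A^1=\mathcal Z^\circ$. Then $(\mathcal Z,C')$ is smoothly equivalent to $(X,\xi)$. The point $C'$ is an orbit of codimension $n+1$ in $\mathcal Z$. Any orbit in $\mathcal Z$ having $C'$ in its closure meets $\mathcal Z^\circ$. It is therefore the dense orbit or a fixed point, and in the latter case it equals $\{C'\}$. The link from $\mathcal G$ to $\operatorname{Mod}^d_\Delta$ now gives the claim for $M=P/C$ and $N=P/C'$. ∎

## 3. Passage to a prescribed algebra. Regularity in codimension one and hardness of degeneration

The algebra in Corollary C depends on the singularity. To remove this dependence, we use the notion of controlled wildness due to Ringel and Han (see [**12**], [**11**]). Let $\Sigma=K\langle a,b\rangle$ be the free algebra on two generators.

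**Definition.** Given $\Lambda$-modules $Q,Z,Z'$, let $\mathcal Q(Z,Z')$ be the space of homomorphisms $Z\to Z'$ which factor through a finite direct sum of copies of $Q$. A faithful exact functor $F$ from a module category to $\Lambda\text{-mod}$ is *controlled by* $Q$ if
$$\operatorname{Hom}_\Lambda(FL,FL')=F\operatorname{Hom}(L,L')\oplus\mathcal Q(FL,FL')\tag{4}$$
for all $L,L'$. The algebra $\Lambda$ is *finitely controlled wild* if some $\Lambda$-$\Sigma$-bimodule $T_0$, free of finite rank over $\Sigma$, gives such a functor $T_0\otimes_\Sigma-$ for some $Q$.

The case $Q=0$ is *strict wildness*. Recall that the path algebra of a connected quiver which is neither Dynkin nor Euclidean is strictly wild. Recall also that the modules over any finite dimensional algebra admit a fully faithful exact functor to those over any strictly wild algebra (see [**17**, Chapter XIX]). The local algebra $K[a,b,c]/(a,b,c)^2$ is finitely controlled wild, with $Q$ simple, without being strictly wild. For further examples, see [**12**].

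In the next theorem, the preservation of singularity types can also be derived from Zwara's theorem on hom-controlled functors [**20**], once a suitable functor has been found. We give a direct argument which covers minimality as well. Recovering a module by factoring out $\mathcal Q$ is an idea from [**11**], and the use of generic matrices follows [**15**].

**Theorem D.** *Let $\Lambda$ be finitely controlled wild and $\Delta$ finite dimensional. Then there is an exact functor $F:\Delta\text{-mod}\to\Lambda\text{-mod}$ with the following properties. For $M,N$ with the same composition factors, $M\le N$ if and only if $FM\le FN$. Moreover, $F$ preserves codimension, singularity type and minimality of degenerations. Every fully faithful exact functor $\Delta\text{-mod}\to\Lambda\text{-mod}$ has these properties.*

*Proof.* Let $F_0=T_0\otimes_\Sigma-$ be controlled by $Q$. We first construct a functor $F$ on $\Delta\text{-mod}$ such that
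$$F\text{ is controlled by }Q,\text{ and }\operatorname{Hom}_\Lambda(Q,F-),\ \operatorname{Hom}_\Lambda(F-,Q)\text{ are exact.}\tag{5}$$
A fully faithful exact functor satisfies (5) with $Q=0$.

For a $\Sigma$-module $L$, put
$$\delta(L)=\dim\operatorname{Hom}_\Lambda(Q,F_0L)+\dim\operatorname{Hom}_\Lambda(F_0L,Q).$$
The first of these spaces is the kernel of a fixed matrix over $\Sigma$, evaluated on $L$. The second is dual to $Q^*\otimes_\Lambda F_0L$, which is the cokernel of another such matrix. By a theorem of Amitsur, two generic $k\times k$ matrices lie in a division subring of the matrix ring over the function field of $\operatorname{Mod}_\Sigma^k$. Gaussian elimination over this division ring shows that the generic rank of any matrix over $\Sigma$ on $k$-dimensional modules is divisible by $k$. So the minimum of $\delta$ on $\operatorname{Mod}^k_\Sigma$, which is attained on a dense open set, equals $k\delta_k$ for an integer $\delta_k\ge0$.

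Fix $k\geq 1$ with $\delta_k$ least. Then $\delta(L)\ge\delta_k\dim L$ for all $L$. Simple modules form a dense open subset of $\operatorname{Mod}^k_\Sigma$, and there is no dense orbit. We may therefore choose pairwise non-isomorphic $k$-dimensional simple modules $S_0,\dots,S_5$ for which equality holds. As $\delta$ is subadditive on short exact sequences, equality holds for all modules with composition factors among the $S_i$. On these modules $\delta$ is thus additive, which forces both left exact functors $\operatorname{Hom}_\Lambda(Q,F_0-)$ and $\operatorname{Hom}_\Lambda(F_0-,Q)$ to be exact.

For $1\le i\le5$ we have $\dim\operatorname{Ext}^1_\Sigma(S_i,S_0)=k^2$. Choose cocycles $\zeta_i$ representing nonzero classes. To a representation $(\gamma_i:L_i\to L_0)_{1\le i\le5}$ of the five subspace quiver, assign the extension of $\bigoplus_{i\geq1}S_i\otimes L_i$ by $S_0\otimes L_0$ with cocycle $(\zeta_i\otimes\gamma_i)$. This functor is exact. It is fully faithful, because a homomorphism between two such extensions is determined by the maps it induces on $L_0,\dots,L_5$, and compatibility with the extension classes says precisely that these commute with the $\gamma_i$. The five subspace quiver is strictly wild, so we may precede this functor by a fully faithful exact functor on $\Delta\text{-mod}$. Following it by $F_0$, we obtain (5).

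It remains to derive the stated properties from (5). We have $F\cong T\otimes_\Delta-$, where the bimodule $T=F\Delta$ is projective over $\Delta$. Thus $F$ takes vector bundles of modules to vector bundles of modules, and in particular it preserves degenerations.

By (4), the bifunctor $\mathcal Q(F-,F-)$ is a direct summand of $\operatorname{Hom}_\Lambda(F-,F-)$, so it is left exact in each variable. It is also a quotient of $\operatorname{Hom}_\Lambda(Q,F-)\otimes_K\operatorname{Hom}_\Lambda(F-,Q)$, so by (5) it is exact in each variable. The exact functor $\mathcal Q(F-,FL)$ is represented by its value $\mathcal Q(T,FL)$ at $\Delta$, which is therefore an injective $\Delta$-module. For a $\Lambda$-module $Z$, consider the exact sequence of $\Delta$-modules
$$0\longrightarrow\mathcal Q(T,Z)\longrightarrow\operatorname{Hom}_\Lambda(T,Z)\longrightarrow GZ\longrightarrow0\tag{6}$$
defining a functor $G$. By (4), the natural map $L\to GFL$ is an isomorphism. In particular, $FL\cong FL'$ implies $L\cong L'$.

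Now fix $M$. Let $\mathcal U$ be the set of $Z\in\overline{\mathcal O(FM)}$ such that
$$\operatorname{Hom}_\Lambda(T,Z),\qquad\operatorname{Hom}_\Lambda(Q,Z),\qquad\mathcal Q(T,Z)$$
have the same dimensions as for $Z=FM$, and such that $\mathcal Q(T,Z)$ is injective. This set is open. Indeed, imposed in the given order, each of the first three conditions says that a map of vector bundles has its generic rank, and the last condition is open because injective modules have open orbits.

Over $\mathcal U$, the terms of (6) form vector bundles of $\Delta$-modules. Since $\mathcal U$ is irreducible, the injective modules $\mathcal Q(T,Z)$ are all isomorphic. Since $GZ\cong M$ on a dense set, all the $GZ$ are degenerations of $M$.

Suppose that $L$ has the same composition factors as $M$ and that $FM\le FL$. The exactness statements above, together with (6), show that $FL\in\mathcal U$. Hence $M\le GFL\cong L$. This proves the first property.

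For the others, let $W$ be the variety of triples $(L,Z,\varphi)$, where $L\in\overline{\mathcal O(M)}$, $Z\in\overline{\mathcal O(FM)}$, and $\varphi:FL\to Z$ is an isomorphism. We show that the two projections form a link. The condition on orbits holds because $F$ reflects isomorphism of modules. To give a triple is to give $L$ and a basis of $FL$, so the first projection is a principal bundle.

The second projection takes its values in $\mathcal U$. A triple determines a basis of $GZ$, by means of $L\cong GFL\to GZ$. The adjoint $L\to\operatorname{Hom}_\Lambda(T,Z)$ of $\varphi$ then determines a $\Delta$-linear section $\sigma$ of (6). Conversely, a point $Z\in\mathcal U$, a basis of $GZ$, and a section $\sigma$ with bijective adjoint $FGZ\to Z$ determine a triple. These constructions are mutually inverse morphisms.

Locally on $\mathcal U$, the sections of (6) are the solutions of an inhomogeneous linear system with regular coefficients. The system is solvable at every point, since $\mathcal Q(T,Z)$ is injective. The solution space $\operatorname{Hom}_\Delta(GZ,\mathcal Q(T,Z))$ of the homogeneous system has constant dimension, since the target is a fixed injective module and the source has fixed composition factors. So the sections form an affine bundle over $\mathcal U$. Therefore $W$ is open in an affine bundle over the frame bundle of the $GZ$, and the second projection is smooth. ∎

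We can now prove the main result.

**Theorem E.** *Let $\Lambda$ be a finitely controlled wild algebra. For a point $\xi$ of a scheme $X$ of finite type over $K$, the following conditions are equivalent:*

1. *The local ring of $X$ at $\xi$ is reduced and equidimensional.*
2. *The type of $(X,\xi)$ is $\operatorname{Sing}(M,N)$ for a degeneration over some finitely generated algebra.*
3. *The type of $(X,\xi)$ is $\operatorname{Sing}(M,N)$ for a minimal degeneration of $\Lambda$-modules.*

*If $X$ is an equidimensional closed subvariety of $\mathbb A^n$, the degeneration in condition 3 can be chosen of codimension $n+1$.*

*Proof.* Under condition 1, the point $\xi$ has a reduced equidimensional affine neighbourhood. Corollary C and Theorem D then give condition 3 and the final assertion. Condition 3 trivially implies condition 2. Condition 2 implies condition 1, because orbit closures are reduced and irreducible, and because reducedness and equidimensionality of local rings ascend and descend along smooth morphisms. ∎

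*Remark.* Take $\Lambda=\Sigma$, so that the orbits are conjugacy classes of pairs of matrices. A cuspidal plane curve yields a minimal degeneration of codimension $3$ at which the orbit closure is Cohen–Macaulay but singular in codimension one. The cone over a projectively normal abelian surface yields one at which it is normal but not Cohen–Macaulay. In characteristic zero, the cone over a smooth plane cubic yields a normal Gorenstein singularity which is not rational, at a minimal degeneration of codimension $4$. We do not decide whether normality can fail at a degeneration of codimension $2$.

As a first application, we characterize the quivers whose orbit closures are regular in codimension one. The positive half is a consequence of three theorems of Zwara.

**Corollary F.** *Let $\Gamma$ be a finite connected quiver. All orbit closures of $K\Gamma$-modules are regular in codimension one if and only if $\Gamma$ is Dynkin or Euclidean.*

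*Proof.* If $\Gamma$ is neither, apply Theorem E to a singular curve. If $\Gamma$ is Dynkin or an oriented cycle, each orbit closure contains only finitely many orbits, and it is smooth along those of codimension one [**22**].

So let $\Gamma$ be Euclidean and acyclic. By [**19**], each minimal degeneration $M<N$ comes from an exact sequence $0\to L\to M\to L'\to0$ with $N\cong L\oplus L'$. By [**23**], each degeneration of codimension two has the type of a Kleinian singularity of type $A$ or of a cone over a rational normal curve. Together with [**22**], this gives normality at all degenerations of codimension at most two.

Let $D$ be an irreducible component of $\overline{\mathcal O(M)}\setminus\mathcal O(M)$ of codimension one. Let $D^\circ$ be the dense open set of those points which have maximal orbit dimension in $D$ and lie on no other boundary component. For $N\in D^\circ$, the degeneration $M<N$ is minimal.

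In the corresponding exact sequence, choose indecomposable summands $L_1$ of $L$ and $L_1'$ of $L'$ for which the component of the extension class is nonzero. Write $N=L_1\oplus L_1'\oplus N_0$. Scaling the other components to zero gives $M\le M_1\oplus N_0<N$, where $M_1$ is a non-split extension of $L_1'$ by $L_1$. By minimality, $M\cong M_1\oplus N_0$. This leaves finitely many possibilities for $M_1$ and $N_0$.

The indecomposable modules of bounded dimension are covered by finitely many one-parameter families, and all but finitely many of them lie in homogeneous tubes. If $L_1$ and $L_1'$ both lie in homogeneous tubes, they lie in the same one, and this tube contains a summand of $M$. There are only finitely many such pairs. In all other cases, one of $L_1,L_1'$ belongs to a fixed finite set. So the modules in $D^\circ$ are covered, up to isomorphism, by finitely many one-parameter families.

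Hence $\dim D\le\dim\mathcal O(N)+1$ for $N\in D^\circ$, and $M<N$ has codimension at most two. The orbit closure is therefore normal at $N$, so $D$ is not contained in its singular locus. ∎

The second application exploits the explicit form of our chart. For matrix tuples under simultaneous conjugation, one can decide in polynomial time whether two orbit closures intersect [**9**]. Containment in an orbit closure is known to be NP-hard for certain actions on tensors [**2**]. We show that it is already NP-hard for conjugation.

**Corollary G.** *It is NP-hard to decide, for two pairs of square integer matrices read over $K$, whether the second lies in the closure of the conjugacy class of the first.*

*Proof.* Take an instance of 3-SAT in the variables $x_1,\dots,x_{n-1}$. Let $\psi_1,\dots,\psi_k$ consist of the polynomials $x_i^2-x_i$ and, for each clause, the product of three factors $x_i$ or $1-x_i$ which vanishes exactly when the clause is satisfied. Put
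$$q=x_n^3,\qquad p_j=q\,\psi_j(x_1/x_n,\dots,x_{n-1}/x_n)\ \ (j\le k),\qquad p_{k+i}=qx_i\ \ (i\le n).$$
Apply the construction of Theorem A with $m=k+n$ and $l=7$. Let $C'$ be the row space of $(0\mid1_r\mid[f_1]\cdots[f_m])$.

We claim that $C'\in\mathcal Z$ exactly when the functions $p_j/q$ have a common zero on $Y$. The $f_j$ have no constant terms, so necessity follows from the top entry of (2). Conversely, at a common zero all $x_i$ vanish, so $U$ becomes the identity. By (2), the corresponding point of $Y\times\{0\}$ is $C'$.

If $\xi$ is a common zero of the $\psi_j$, the substitution $x\mapsto\lambda(\xi,1)$ maps all $p_j/q$ into $\lambda K[\lambda]$, and $\lambda=0$ gives a common zero on $Y$. Conversely, a common zero on $Y$ gives a maximal ideal of $K[\psi_1,\dots,\psi_k]$ containing all $\psi_j$. The ring $K[x_1,\dots,x_{n-1}]$ is integral over this subalgebra, so lying over produces a common zero of the $\psi_j$. Thus $P/C\le P/C'$ exactly when the instance is satisfiable.

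Finally, let $\eta_1,\dots,\eta_\nu$ be the standard basis of $\Delta$. For a $\Delta$-module $L$, make $FL=L^{\nu+1}$ into a $\Sigma$-module as follows. The element $a$ acts by identity blocks on the superdiagonal. The element $b$ acts by the matrix with first block column $(\eta_1,\dots,\eta_\nu,1)$ and zeros elsewhere. A linear map $FL\to FL'$ commuting with $a$ is an upper triangular block Toeplitz matrix. If it also commutes with $b$, comparison of the last block rows shows that it is block diagonal, and comparison of the first block columns shows that its diagonal block is $\Delta$-linear. So $F$ is exact and fully faithful.

By Theorem D, the instance is satisfiable exactly when $F(P/C)\le F(P/C')$. Since $r=\binom{n+7}{7}$, both modules are given by integer matrices computable in polynomial time. ∎
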